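\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\vk}{\varkappa}
\newcommand{\vf}{\varphi}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\dd}{\mathsf d}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\pf}{\noindent{\bf Proof}. }

\begin{document}

\title[Fick's law without detailed balance]{Fick's law for one dimensional exclusion processes without detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study exclusion processes on the line whose rates are an arbitrary small, finite range, reflection symmetric perturbation of those of the symmetric simple exclusion process. We assume no reversibility, gradient condition or attractiveness, and no invariant measure is known. For densities away from $0$ and $1$ we prove that there is exactly one ergodic invariant measure per density and that the hydrodynamic equation is a nonlinear heat equation. With births and deaths near the boundaries, the stationary state is in local equilibrium and obeys Fick's law.
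\end{abstract}
\maketitle

\section{Introduction}

This paper takes up the study of current reservoirs by De Masi, Presutti, Tsagkarogiannis and Vares \cite{DPTV1}, \cite{DPTV2}. They drive the symmetric simple exclusion process (SSEP) in $[-N,N]$ by births on the right and deaths on the left, at rate of order $1/N$, and prove that the stationary density profile is linear and satisfies Fick's law. The SSEP is chosen for its simplicity. The same picture is expected for a generic conservative dynamics which is mixing enough and has no preferred direction.

Proofs, however, have relied on special structure. The entropy method \cite{GPV} and its non gradient extensions \cite{V}, \cite{Q}, \cite{FUY}, \cite{VY} start from a product or Gibbs invariant measure. The same is true for mean zero asymmetric systems \cite{X}, for the derivations of Fick's law in \cite{ELS}, \cite{KLO}, and for the recent quantitative and fluctuation results \cite{FGW}, \cite{GZ}, \cite{LS}. Attractiveness can replace knowledge of the invariant measures on the Euler scale \cite{BGRS}. An arbitrarily small change of the rates can destroy all these properties. It is then not even clear that the invariant measures are labelled by the density, or that they carry no current.

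Our goal is to prove diffusive behavior for \emph{all} reflection symmetric rates of a given range in a neighborhood of the SSEP. Theorem \ref{T1} classifies the invariant measures, Theorem \ref{T2} gives the hydrodynamic limit, and Theorem \ref{T3} gives the non equilibrium stationary state. There are two restrictions. The size of the neighborhood depends on the distance of the densities from $0$ and $1$. Also, our reservoirs inspect $K$ sites drawn from a thin boundary layer, rather than the last $K$ sites as in \cite{DPTV2}.

The proof is an induction on scales for the height function. Its general form comes from the work of Bricmont and Kupiainen \cite{BK1}, \cite{BK2} and of Sznitman and Zeitouni \cite{SZ} on diffusion in symmetric random environments. Here the environment is the conserved field itself, so its mixing properties must be proved as part of the induction. Large fluctuations are controlled by tools from the theory of viscosity solutions: the doubling of variables of Ishii and Lions \cite{IL}, and the growth argument of Krylov and Safonov \cite{KS}, used for a restricted set of test functions in the spirit of Savin \cite{S}.

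\section{Model and main results}

Fix $R_0\ge1$. Let $q$ be a function of the occupation numbers $\eta(x)\in\{0,1\}$, $1-R_0\le x\le R_0$, such that
\begin{equation}\label{2.1}
|q-1|\le\eps,\qquad q(\eta)=q(\check\eta),\quad\text{where }\check\eta(x)=\eta(1-x).
\end{equation}
With $\tau_x$ the shift and $\eta^{(x,x+1)}$ the configuration after an exchange, the generator is
\begin{equation}\label{2.2}
\mathcal Lf(\eta)=\frac12\sum_x q(\tau_x\eta)\,[f(\eta^{(x,x+1)})-f(\eta)].
\end{equation}
For example, a particle at $x$ may jump to each empty neighbor at rate $\frac12[1+\eps\,\eta(x-2)\eta(x+2)]$, which violates Kolmogorov's criterion for reversibility. Time is not speeded up.

\begin{thm}\label{T1}
For any $R_0$ and $a\in(0,\frac12)$ there is $\eps_0>0$ such that the following holds under \eqref{2.1} with $\eps\le\eps_0$. For each $\rho\in[a,1-a]$ the process on $\Z$ has a translation invariant, spatially mixing invariant measure $\mu_\rho$ of density $\rho$, weakly continuous in $\rho$. If $\eta_0$ has density $\rho$ on both half lines, the law of $\eta_t$ converges to $\mu_\rho$. In particular $\mu_\rho$ is the only spatially ergodic invariant measure of density $\rho$.
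\end{thm}

\begin{thm}\label{T2}
Under the same assumptions there is a continuous function $D:[a,1-a]\to[\frac12,2]$, with $\sup|D-1|\to0$ as $\eps\to0$, with the following property. Suppose that the initial empirical density of the process on $\Z/N\Z$ converges weakly, in probability, to a measurable profile $\rho_0$ with values in $[a,1-a]$. Then at time $N^2t$ it converges to the unique weak solution of
\begin{equation}\label{2.3}
\partial_t\rho=\tfrac12\,\partial_r\big(D(\rho)\,\partial_r\rho\big),\qquad\rho(\cdot,0)=\rho_0 .
\end{equation}
For every $t>0$ and $r$, the law of $\tau_{[Nr]}\eta_{N^2t}$ converges to $\mu_{\rho(r,t)}$.
\end{thm}

We now add the reservoirs. Restrict \eqref{2.2} to the bonds of $\La_N=[-N,N]\cap\Z$, computing $q$ as if the outside were empty. Fix $j>0$ and an integer $K\ge1$, and let $I_+$ and $I_-$ be the last and the first $[\sqrt N]$ sites. At rate $j/(2N)$ we draw $K$ independent uniform sites of $I_+$ and fill the rightmost empty one among them, if any. At the same rate we draw $K$ sites of $I_-$ and empty the leftmost occupied one, if any. Let $\nu_N$ be the stationary measure.

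\begin{thm}\label{T3}
Given $R_0,j,K$, let $a$ and then $\eps$ be small enough. There is a unique pair $(\rho^*,J)$, with $\rho^*:[-1,1]\to[a,1-a]$, such that
\begin{equation}\label{2.4}
D(\rho^*)\frac{d\rho^*}{dr}=J=j\big(1-\rho^*(1)^K\big)=j\big(1-(1-\rho^*(-1))^K\big).
\end{equation}
The mean stationary current from right to left is $(J+o(1))/(2N)$. The empirical density converges to $\rho^*$ in $\nu_N$-probability. For distinct $r_1,\dots,r_k\in(-1,1)$ and local functions $f_i$,
\[
\lim_{N\to\infty}\nu_N\Big(\prod_{i=1}^kf_i(\tau_{[Nr_i]}\eta)\Big)=\prod_{i=1}^k\mu_{\rho^*(r_i)}(f_i).
\]
\end{thm}

For $D\equiv1$, \eqref{2.4} is the profile of Theorem 2.2 in \cite{DPTV2}. All three theorems follow from Theorem \ref{ind}, which is proved in Sections 3--8.

\section{The inductive hypotheses}

A configuration is described by a height function $h:\Z\to\Z$ with $h(x)-h(x-1)=\eta(x)$. An exchange at $(x,x+1)$ changes only $h(x)$, by the discrete Laplacian $\Delta h(x)$; we call this a flip. By \eqref{2.1} the dynamics is invariant under the \emph{reflection} $h\mapsto-h(-\,\cdot)$. Given a slope $\rho$, we always write $v(x)=h(x)-\rho x$.

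\smallskip
\noindent{\bf Notation.} $P_t$ is the semigroup on $\Z$, $G_t=e^{t\Delta/2}$, and $\|\cdot\|$ is total variation distance. We write $Q_r(x,t)=[x-r,x+r]\times[t-r^2,t]$. A \emph{local process} in an interval is an adapted process of height functions whose flips in the interval have the intensities \eqref{2.2} and are never simultaneous. It is arbitrary elsewhere. This notion is preserved by restarting at a stopping time.

We freely use two standard facts. The flips at a site are dominated by a Poisson process of rate one, and influence travels farther than $C(t+n)$ in time $t$ with probability at most $e^{-n}$. In particular, events of superpolynomially small probability do not affect the moments below.

Fix $\alpha=1/10$ and $\theta=10^{-4}$. Then choose successively small absolute constants $\gamma\ll\theta$, $b\ll\gamma^2$, $\kappa\ll b$. Set
\[
\I_\ell=\Big[\frac a2-\frac1{\log\ell},1-\frac a2+\frac1{\log\ell}\Big],\quad
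W_\ell=\ell\log^2\ell,\quad
\om_\ell(s)=\ell^{-b}s^{\frac12+6b}+\ell^{\frac16+b}.
\]
Note that $\om_\ell(s)\ge s^{1/2+3b}$. We call $h$ \emph{$(\ell,M)$-flat} if
\[
|v(x)-v(y)|\le M\om_\ell(|x-y|)\qquad\text{for }|x|,|y|\le\ell^4/M,
\]
and \emph{$\ell$-flat} if this holds with $M=1$. Flatness at another site is defined by translation.

The following four statements are required for all $\rho\in\I_\ell$. They involve numbers $D_\ell(\rho)\in[\frac12,2]$ and $S_\ell(\rho)\in[\frac a{16},1]$. In the last three, $h$ and $h'$ are any $(\ell,100)$-flat initial data.

\smallskip
\noindent$(\mathrm B_\ell)$ \emph{Barriers.} Let $A=\ell^{1/2+\kappa}$ and $\vf=\beta+\rho x+kx^2/2+pt$, where $|k|,|p|\le\ell^{-3/2+2\kappa}$ and $p\ge D_{\sqrt\ell}\,k/2$. Consider a local process in $[-\ell,\ell]$ with $h_0\le\vf(\cdot,0)$ there. With probability at least $1-\ell^{-20}$ there is no $t\le\ell^2$ such that
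\begin{equation}\label{3.1}
h\le\vf+A\ \text{ on }[-\ell,\ell]\times[0,t],\qquad h_t(0)\ge\vf(0,t)+A-\sqrt\ell .
\end{equation}

\noindent$(\mathrm G_\ell)$ \emph{Mean and covariance.} For $t\le\ell^2$ and $|y|\le\ell^2$,
\begin{gather*}
|\E_hv_t(0)-G_{D_\ell t}v(0)|\le\ell^{\frac12-\alpha},\\
\Big|\Cov_h(v_t(0),v_t(y))-S_\ell\int_0^tG_{2D_\ell s}(0,y)\,ds\Big|\le\ell^{1-\frac\alpha2}.
\end{gather*}

\noindent$(\mathrm R_\ell)$ \emph{Range.} If $h,h'$ differ only at $0$ and $t\le\ell^2$, the two laws of $(h_t(x))_{|x|>W_\ell}$ are within $\ell^{-1/\kappa}$.

\smallskip
\noindent$(\mathrm C_\ell)$ \emph{Contraction.} Let $\ell_-=\ell^{1/(1+\gamma)}$. If $h=h'$ outside $[-3W_{\ell_-},3W_{\ell_-}]$, then
$\|\delta_hP_{\ell^2}-\delta_{h'}P_{\ell^2}\|\le(\ell_-/\ell)^{\frac32-\frac\gamma4}$.

\begin{thm}\label{ind}
Let $\ell_0$ be large, $\ell_1=\ell_0^{3/b}$, and then let $\eps$ be small. There are $D_\ell,S_\ell$, equal to $1$ and $\rho(1-\rho)$ for $\ell\le\ell_1$, such that the four statements hold for all $\ell\ge\ell_0$.
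\end{thm}

The coefficients at different scales are automatically close. For $\la\le\la'\le2\la$, apply $(\mathrm G_\la)$ and $(\mathrm G_{\la'})$ at time $\la^2$ to $h(x)=[\rho x+\sqrt\la\cos(x/\la)]$. Summing over dyadic scales we get
\begin{equation}\label{3.2}
|D_\la-D_\ell|\le C\la^{-\alpha},\qquad|S_\la-S_\ell|\le C\la^{-\alpha/2},\qquad\la\le\ell,
\end{equation}
whenever (G) holds up to $\ell$. In particular the coefficients remain well inside their prescribed ranges.

\begin{lemma}\label{base}
If $\ell_0$ is large and $\eps$ is small, the four statements hold for $\ell_0\le\ell\le\ell_1$.
\end{lemma}

\pf First let $\eps=0$; we obtain the bounds with room to spare. Now $dh=\frac12\Delta h\,dt+d\mathcal M$, with orthogonal martingales $\mathcal M(x)$ having unit jumps and brackets $\frac12(\eta(x)-\eta(x+1))^2dt$. Up to time $\ell^2$ and on polynomially many sites, the stochastic convolution is at most $\ell^{1/2+\kappa/2}$, except with superpolynomially small probability. This holds also with Dirichlet conditions.

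The function $\vf$ in (B) is a supersolution of the discrete heat equation. So the first condition in \eqref{3.1} gives $\vf(0,t)+A-h_t(0)\ge cA-\ell^{1/2+\kappa/2}$, which proves (B). Statement (R) holds because under stirring the two discrepancies are random walks.

In (G) the mean is exact. The profile $\rho_s=G_s\eta$ has gradient $O((1+s)^{-1/2})$. By duality, $\Cov(\eta_t(x),\eta_t(x+1))$ is, up to a factor $-\frac12$, the time integral of the squared gradient against the probability that the two dual particles are adjacent. Its size is therefore at most $C\int_0^t(1+t-s)^{-1/2}(1+s)^{-1}ds$. By flatness $|\rho_s-\rho|\le\ell^{-1/5}$ for $\ell\le s\le\ell^2$ and $|x|\le\ell^3$. At these times the brackets have mean rate $\rho(1-\rho)+O(\ell^{-1/5})$, and (G) follows.

For (C) we use the area martingale, as in \cite{L}. Comparing both data with $h\vee h'$, we may assume $h\le h'$. Use one clock for each site, height and direction of flip. This preserves the order, and $\mathcal A_t=\sum_x(h_t'-h_t)(x)$ is a martingale with unit jumps and $\mathcal A_0\le\ell_-^{3/2}\ell^{7b}$.

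Fix $t\in[\ell^2/2,\ell^2]$. Except with superpolynomially small probability, $h'_t-h_t\le\ell^{1/2+7b}$ and $\eta_t$ has no constant run of length $\ell^b$ in $[-\ell^3,\ell^3]$; the latter follows from negative correlation \cite[Ch.~VIII]{Li}. Each interval of disagreement contains a corner of $h_t$ or $h'_t$. Hence $\mathcal A_t$ jumps at rate at least $u\mathcal A_t$, where $u=\ell^{-1/2-9b}$. With $1-z_t=(1+u(\ell^2-t)/2)^{-1}$, the process $z_t^{\mathcal A_t}$ is thus a submartingale up to a superpolynomially small error. The probability that $\mathcal A_{\ell^2}>0$ is therefore at most $C(\ell_-/\ell)^{3/2}\ell^{16b}$, which gives (C).

Now fix $\ell_1$ and let $\eps\to0$. Statement (B) persists by Girsanov's formula in $[-\ell,\ell]\times[0,\ell^2]$. For the others, view the process as the SSEP with speed $1-\eps$, plus exchanges attempted at extra clocks of rate $\eps$, common to both copies. With probability tending to one no extra clock rings in $[-\ell^4,\ell^4]\times[0,\ell^2]$. We conclude by the finite speed of propagation. \qed

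\smallskip
It remains to prove the inductive step. \emph{In Sections 5--8 we assume the four statements at all scales in $[\ell_0,\ell]$ and prove them at scale}
\[
L=\ell^{1+\gamma}\ge\ell_1 .\qquad\text{We put }\Ga=L/\ell .
\]
Throughout, $\rho\in\I_L$ and $L$ is large. Constants do not depend on $q$, $\rho$ or $L$. \emph{Negligible} means smaller than any power of $L$, and \emph{w.o.p.} means outside an event of negligible probability.

\section{Monotonicity properties}

The process is not attractive, but it can be compared with smooth functions. In this section we assume only $(\mathrm B_\la)$ for $L^{b/3}\le\la\le\bar r$, where $\bar r\le L$. All radii are at most $2\bar r$. A slope is \emph{admissible} if it is within $\kappa/(2\log L)$ of $\I_L$. By reflection, every statement has a mirror image with the inequalities reversed.

\begin{lemma}\label{comp}
Let $r\ge L^{b/2}$, $r\le r'\le r^4$ and $r^{1/2+4\kappa}\le H\le r$. Define $\la$ by $\la^{-\frac32(1-\kappa)}=H/r^2$. On $[-r',r']\times[0,Cr^2]$ let $\vf_t,\vf_{xx}$ be $O(H/r^2)$, with oscillation $O(Hs/r^3)$ on cylinders of radius $s$. Suppose that
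\[
\vf_x\in\I_\la,\qquad\vf_t\ge\tfrac12D_{\sqrt\la}(\vf_x)\,\vf_{xx}.
\]
For a local process the following holds w.o.p., for all $t\le Cr^2$. If $h\le\vf$ at time $0$, and on $\{r'-r/2\le|x|\le r'\}$ up to time $t$, then $h\le\vf+Hr^{-\kappa/4}$ on $[-r',r']\times[0,t]$.
\end{lemma}

\pf We have $r^{2/3}\le\la\le r^{1-5\kappa/3}$. Let $A=\la^{1/2+\kappa}$, and divide time into rounds. Round $i\ge0$ starts with $h\le\vf+iA$. It ends after time $\la^2$, or earlier if $h$ reaches $\vf+(i+1)A-1$ at some site $x$.

Suppose it ends early with $|x|<r'-r/2$. On the cylinder of radius $\la$ around $x$, the function $\vf$ differs from its Taylor polynomial by $O(H\la^3/r^3)=o(\sqrt\la)$. After a vertical shift, this polynomial satisfies the assumptions of $(\mathrm B_\la)$, and \eqref{3.1} occurs. So such an end has conditional probability at most $3r^4\la^{-20}\le3\la^{-14}$.

Let $n=\lceil Cr^2/\la^2\rceil$. The probability of $n$ such ends among the first $2n$ rounds is at most $(12\la^{-14})^n$, which is negligible. Otherwise, under the lateral condition, $2n$ rounds cover $[0,t]$. Finally $2nA\le CH\la^{-\kappa/2}\le Hr^{-\kappa/4}$. \qed

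\smallskip
Since $\la\le L^{1-\kappa}$, the interval $\I_\la$ contains all admissible slopes with a margin. Put $\mathcal P(k)=\max(k,k/4)$, so that $D_\la k/2\le\mathcal P(k)$.

\begin{lemma}\label{good}
For a local process in a space-time domain of polynomial size, the following hold w.o.p., together with their mirror images, in all cylinders contained in the domain.

{\rm(i)} No site flips more than $L^{2b}$ times in a time interval of length $L^{2b}/8$.

{\rm(ii)} Let $R\ge L^{b/2}$ and $\vk=R^{-3/2+4\kappa}$. Let $\vf_t,\vf_{xx}$ be $O(\vk)$ with oscillation $o(\vk)$ on $Q_R(z)$, and let $\vf_x(z)$ be admissible. If $h-\vf\le(h-\vf)(z)+o(\vk R^2)$ on $Q_R(z)$, then
\begin{equation}\label{4.1}
\vf_t(z)\le\mathcal P(\vf_{xx}(z))+o(\vk).
\end{equation}

{\rm(iii)} Let $s\ge\sqrt L$, $s^{1/2+4\kappa}\le H\le Cs/\log^2L$, $t_0\le t\le t_0+4s^2$ and $w=\beta-v$. Suppose that $w\ge0$ on $[x_0-11s,x_0+11s]\times[t_0,t]$ and $w(\cdot,t_0)\ge H$ on $[x_0-s,x_0+s]$. Then $w(x_0,t)\ge cH$, with $c>0$ absolute. If $t\ge t_0+s^2$, the same bound holds on $[x_0-2s,x_0+2s]$.
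\end{lemma}

\pf (i) is a Poisson estimate. For the other two we apply Lemma \ref{comp} to families of barriers with finitely many parameters. We take a union bound over a polynomially fine grid of parameters and initial times, the additive constant being measured from the initial height at the center. In (iii), rounding $t_0$ is harmless by (i).

For (ii) take $z=0$, and replace $\vf$ by its Taylor polynomial. Suppose \eqref{4.1} fails by $\delta\vk$, with $\delta>0$ fixed. Then $\vf+\delta\vk(x^2-t)/4$ is still a strict supersolution. It exceeds $\vf$ by at least $\delta\vk R^2/16$ near the bottom of $Q_R$ and for $|x|\ge R/2$, while it equals $\vf$ at $z$. This contradicts Lemma \ref{comp}.

For (iii) let $T=t+10^{-2}$ and $\psi(x,t)=10^{-4}(T^{-2}e^{-x^2/T}-e^{-20})$. A direct computation gives $\psi_t\le d\,\psi_{xx}$ for all $d\in[\frac14,1]$. At time $0$ we have $\psi\le\mathbf 1_{[-1,1]}$. For $t\le4$ we have $\psi\le0$ if $|x|\ge10$, while $\psi\ge2c$ on $\{0\}\times[0,4]$ and on $[-2,2]\times[1,4]$. Use the barrier $\beta+\rho x-H\psi((x-x_0)/s,(t-t_0)/s^2)$. \qed

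\smallskip
The next two lemmas are deterministic consequences of (i)--(iii). Their constants are absolute.

\begin{lemma}\label{hol}
Let $r\ge L^b$, $\osc_{Q_r(z_0)}v\le H$ and $s\le r$.

{\rm(a)} Suppose that $H\le2r/\log^2L$, or that $\rho\in[\frac{3a}4,1-\frac{3a}4]$ and $H\le c\,a\,r$. Then $\osc_{Q_s(z_0)}v\le C(Hs/r+s^{3/4}+L^{3b})$.

{\rm(b)} If $H\le r^{4/5}$, then $\osc_{Q_s(z_0)}v\le C(H(s/r)^{0.9}+s^{1/2+5\kappa}+L^{3b})$.
\end{lemma}

\pf Take $z_0=0$. Let $\dd(x,t)=(x^4+64t^2)^{1/4}$ and $\chi=16H(x^2-t)/r^2$. In the two cases let, respectively,
\[
\Omega(\dd)=10^4H\Big(\frac\dd r-\frac16\Big(\frac\dd r\Big)^{3/2}\Big)+\dd^{3/4},\qquad
\Omega(\dd)=10^4H\Big(\frac\dd r\Big)^{0.9}+\dd^{1/2+5\kappa},
\]
and put $U=\Omega\circ\dd$. It suffices to show that on $Q_r\times Q_r$
\[
v(z)-v(z')-U(z-z')-\chi(z)-\chi(z')\le2L^{3b}.
\]
Suppose not, and take $z,z'$ within $1$ of the supremum. Then $z,z'\in Q_{r/4}$, and by (i) the distance $\dd=\dd(z-z')$ lies in $[L^b,r]$. In this range $900H/r^2\le-\Omega''\le\Omega'/\dd$. Write $z-z'=(x,t)$ and $\zeta=8|t|/\dd^2\in[0,1]$. Then
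\[
|U_t|=4\zeta\,\Omega'/\dd,\qquad U_{xx}=(1-\zeta^2)^{3/2}\Omega''+3\zeta^2(1-\zeta^2)^{1/2}\Omega'/\dd .
\]
With $\vk=\zeta\Omega'/\dd+|\Omega''|$, both derivatives are $O(\vk)$, and
\begin{equation}\label{4.2}
|U_t|-\mathcal P(U_{xx})\ge\zeta\Omega'/\dd+\tfrac14(1-\zeta^2)^{3/2}|\Omega''|\ge\vk/10 .
\end{equation}
Let $R$ correspond to $\vk$ as in (ii). In case (b) we have $R=o(\dd)$ and $\Omega'/\dd\le C|\Omega''|$. In case (a) we have $R\le C\dd^{5/6+3\kappa}$, $\Omega'\le1$ and $|\Omega''|\ge c\,\dd^{-5/4}$. In both cases, on cylinders of radius $R$ the derivatives $U_t,U_{xx}$ vary by at most
\[
C\vk R/\dd+C(R/\dd)^2\Omega'/\dd=o(\vk).
\]
The assumptions on $H$ make the slopes admissible. Apply \eqref{4.1} at $z$ and its mirror image at $z'$. The two inequalities contain $U_t$ with opposite signs, so $|U_t|\le\mathcal P(U_{xx})+48H/r^2+o(\vk)$. This contradicts \eqref{4.2}. \qed

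\begin{lemma}[Harnack inequality]\label{har}
Let $L^{0.9}\le r\le\bar r/C$ and $r^{1/2+6\kappa}\le H\le r^{3/5}$. Suppose that $w=\beta-v\ge0$ on $Q_{Cr}(x_0,t_0)$ and $w(x_0,t_0)\le H$. Then $w(x,t)\le CH$ for $|x-x_0|\le4r$ and $r^2\le t_0-t\le8r^2$.
\end{lemma}

\pf Iterate (iii) along the radii $s,2s,4s,\dots$, and finish with a bounded number of steps at a radius comparable to $r$. This gives an absolute $p\ge10$ with the following property. Let $w\ge H'$ on an interval of radius $s\in[\sqrt L,r]$, centered within $5r$ of $x_0$, at a time in $[t_0-9r^2,t_0-r^2]$. If $H'\le Cs/\log^2L$, then
\begin{equation}\label{4.3}
H'(s/r)^p\le CH .
\end{equation}
(If \eqref{4.3} failed, all amplitudes in the iteration would exceed $H$, so (iii) would indeed apply.)

Suppose that $H_1=w(z_1)\ge C_1H$ at a point $z_1$ of the stated region, with $C_1$ large. Given $z_i$ and $H_i=w(z_i)$, let $r_i=r(H/H_i)^{1/(2p)}$. If $H_i\le r_i/\log^2L$ and $Q_{r_i}(z_i)$ contains a point where $w\ge2H_i$, call it $z_{i+1}$. Otherwise stop. The procedure terminates, and $\sum r_i\le r$. Consider its last point.

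If $H_i\le r_i/\log^2L$, then $0\le w\le2H_i$ on $Q_{r_i}(z_i)$. Lemma \ref{hol} gives $w\ge H_i/2$ on an interval of radius $cr_i$; we use (b) if $2H_i\le r_i^{4/5}$ and (a) otherwise. Then \eqref{4.3} gives $\sqrt{HH_i}\le CH$, which is false for large $C_1$.

If $H_i>r_i/\log^2L$, then $H_i\ge r^{0.9}$. Since $w$ is $1$-Lipschitz in $x$, we have $w\ge s$ on an interval of radius $s=\min(H_i,r)/2$. Now \eqref{4.3} with $H'=s/\log^2L$ gives $\min(\sqrt{HH_i},r)\le H\log^CL$, which is again false. \qed

\smallskip
Let $m(s)=L^{-b}s^{1/2+6b}+s^{1/2+5\kappa}+L^{3b}$. Call $h$ \emph{$M$-tame} if $|v(x)-v(y)|\le Mm(|x-y|)$ for $|x|,|y|\le L^4/M$. We say \emph{tame} when $M$ is some constant independent of $L$. For large $L$,
\begin{equation}\label{4.4}
\text{a tame $h$ is $\la$-flat at every }|x|\le2L^3,\text{ for all }\la\in[L^{\gamma/5},\ell].
\end{equation}

\begin{prop}\label{pres}
Let $\bar r=L$. For each $M$ there is $M'$ such that, w.o.p., for all $t\le4L^2$ and $|x|\le L^4/M'$:

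{\rm(a)} If $h_0$ is $(L,M)$-flat, then $h_t$ is $(L,M')$-flat and $|h_t(x)-h_0(x)|\le M'\om_L(\sqrt t)$. If also $t\ge L^{2/3}$, then $h_t$ is $M'$-tame.

{\rm(b)} If $h_0$ is $M$-tame, then $h_t$ is $M'$-tame and $|h_t(x)-h_0(x)|\le M'm(\sqrt t)$.
\end{prop}

\pf The two initial moduli are comparable to $m(s\vee r_0)$, with $r_0=L^{1/3}$ in (a) and $r_0=L^{5b}$ in (b). For $r_0\le r\le2L$ let $H=CMm(r)$. Apply Lemma \ref{comp}, with $r'=r^3$, to
\[
\vf(y,t)=v_0(x)+\rho y+2H\sqrt{1+(y-x)^2/r^2}+2Ht/r^2 .
\]
The lateral condition holds by the Poisson bound. Together with the mirror statement, this gives $|h_t(x)-h_0(x)|\le CH$ for $t\le r^2$. This controls the increments of $v_t$ at distances $s\ge\sqrt t$, and at all distances when $t\le r_0^2$. For $t\ge r_0^2$ and $s\le\sqrt t$, Lemma \ref{hol}(b) with $r=\sqrt t$ bounds them by $CMm(s)$. \qed

\section{Propagation of the barrier estimate}

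We first extend (R) to larger perturbations.

\begin{lemma}\label{loc}
Let $\la\in[L^{\gamma/5},\ell]$, $t\le\la^2$, and let $h,h'$ be $(\la,30)$-flat. Let $I\subset[-\la^3,\la^3]$ be an interval and $I^+$ its $W_\la$-neighborhood. If $h=h'$ outside $I$, the laws at time $t$ outside $I^+$ are within $L^{-100}$. If $h=h'$ on $I^+$, the same holds for the laws on $I$.
\end{lemma}

\pf The functions $\operatorname{median}(h-n,h',h+n)$, $n=0,1,\dots$, are $(\la,30)$-flat height functions, and consecutive ones differ by at most $1$. We can therefore join $h$ to $h'$ by single flips, flipping each site $x$ exactly $|h(x)-h'(x)|$ times and increasing the modulus by at most $2$. Apply $(\mathrm R_\la)$ to each flip in $[-2\la^3,2\la^3]$. In the second case we follow the path only on $[-\la^4,\la^4]$, and changes outside $[-2\la^3,2\la^3]$ have negligible effect. There are at most $C\la^8$ steps, and $\kappa\ll\gamma$. \qed

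\smallskip
Let $\sqrt L\le\la\le\ell$ and $W=W_\la$. Let $\Pi$ be the kernel $G_{D_\la\la^2}$, restricted to jumps of size at most $W$ and normalized. For a local process and $t\in\la^2\mathbb N$, call the cell $(x,t)$ \emph{regular} if, for $t\le s\le t+\la^2$,
\begin{equation}\label{5.1}
v_s\text{ has modulus }\om_\la\text{ on }[x-3W,x+3W],\qquad|h_s(x)-h_t(x)|\le\om_\la(\la).
\end{equation}

\begin{lemma}\label{lin}
There are variables $\xi_t(x)$, known at time $t+\la^2$ and bounded by $C\om_\la(\la)$, such that in every regular cell
\[
v_{t+\la^2}(x)=\Pi v_t(x)+\xi_t(x)+O(\la^{1/2-\alpha}).
\]
Given the past at time $t$, and up to errors $L^{-80}$, they have mean zero, have variance at most $C\la$, and are uncorrelated at distances larger than $7W$.
\end{lemma}

\pf Let $\hat h_s$ agree with $h_s$ on $[x-3W,x+3W]$ and be continued outside with slope $\rho$, rounded. Let $Y_s=\E_{\hat h_s}h_{t+\la^2-s}(x)$, stopped when \eqref{5.1} first fails, and put $\xi_t(x)=Y_{t+\la^2}-Y_t$.

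If $\hat h_s$ evolved by \eqref{2.2}, $Y$ would be a martingale. Its flips within $2W$ of $x$ do have the right rates. By Lemma \ref{loc}, all other transitions, of $\hat h_s$ or of the generator, contribute a total drift $O(L^{-85})$. The same argument applies to $\E_{\hat h_s}(h_{t+\la^2-s}(x)-Y_t)^2$, which dominates $(Y_s-Y_t)^2$. Now $(\mathrm G_\la)$ gives the formula, the uniform bound and the variance bound. Finally, the processes $Y$ of distant cells have no common jumps. \qed

\begin{prop}\label{B}
$(\mathrm B_L)$ holds.
\end{prop}

\pf We use Section 4 with $\bar r=\ell$. Let
\[
r=\ell/\Ga,\quad n_0=\lceil C_0\log\Ga\rceil,\quad T_0=n_0r^2,\quad X_0=n_0r,\quad\la=\ell\,\Ga^{-C_1},
\]
where $C_0$ and then $C_1$ are large absolute constants. Define $Z_0=0$ and $Z_{t+\la^2}=\Pi Z_t+\xi_t\mathbf 1_{|x|\le L/2}$. Up to time $L^2$, the conditional variances of the terms of $Z_t(x)$ sum to at most
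\[
C\sum_{1\le k\le(L/\la)^2}\frac{\la W_\la}{\la\sqrt k}\le CL\log^2L .
\]
By Bernstein's inequality for martingales, $\sup|Z|\le L^{1/2+\kappa/2}$ w.o.p.

Assume this bound and the event of Lemma \ref{good}. Suppose that \eqref{3.1} occurs at time $t_*$, and let $w=\vf+A-h$. Then $w\ge0$ up to time $t_*$, $w(\cdot,0)\ge A$, and $w(0,t_*)\le\sqrt L$.

On cylinders of radius $C\sqrt{T_0}$, the function $\vf-\rho x$ varies by $o(\sqrt L)$. So Lemma \ref{good}(iii) gives
\begin{equation}\label{5.2}
w(x,t)\ge cA\qquad\text{for }|x|\le3L/4,\quad t\le\min(10T_0,t_*).
\end{equation}
In particular $t_*>10T_0$. The same lemma gives a point $z_1=(x_1,t_1)$ with $t_1\in\la^2\mathbb N$, $t_*-t_1\in[T_0,2T_0]$, $|x_1|\le X_0$ and $w(z_1)\le C\sqrt L$.

Next let $|x|\le L/2$, $10T_0\le t\le t_*$ and $w(x,t)\le A$. On the whole domain $\vf-\rho x$ varies by at most $CL^{1/2+2\kappa}$. Applying Lemma \ref{har} $n_0$ times, we get $w(x',t')\le\Ga^C\sqrt L$ for $|x'-x|\le4X_0$ and $T_0\le t-t'\le8T_0$. Here $C$ is absolute, so the amplitudes stay below $r^{3/5}$ when $\gamma$ is small. For large $C_1$, Lemma \ref{hol}(b) now shows that
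\begin{equation}\label{5.3}
\text{cells with }|x'-x|\le3X_0\text{ and times in }[t-7T_0,t-T_0]\text{ are regular.}
\end{equation}

Fix the realization of the process. Run a random walk with kernel $\Pi$ backwards in time from $z_1$, in steps of length $\la^2$. Stop it as soon as one of the following happens:
\begin{enumerate}
\item $w\ge A$ at its position;
\item its time is at most $10T_0$;
\item it leaves $[-L/2,L/2]$;
\item two of its positions at most $2T_0$ apart in time differ by more than $X_0$.
\end{enumerate}
The probability of (4) is at most $C\Ga^4e^{-cn_0}=o(1)$, and that of (3) is bounded away from one. By \eqref{5.2}, the mean of $w$ at the stopping point is at least $cA$.

Every cell crossed by the walk is regular. Indeed, \eqref{5.3} applies at $(0,t_*)$ during the first $2T_0$ units of time, and afterwards at a point visited between $T_0$ and $2T_0$ units earlier. In regular cells, Lemma \ref{lin} and \eqref{3.2} give
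\[
(w+Z)(\cdot,t+\la^2)\ge\Pi(w+Z)(\cdot,t)-C\la^{1/2-\alpha}-C\la^2L^{-3/2+2\kappa-\alpha/2}.
\]
Over $(L/\la)^2$ steps the errors add up to less than $\sqrt L$. Optional stopping gives $w(z_1)\ge cA-2\sup|Z|-\sqrt L$. Since $A=L^{1/2+\kappa}$, this contradicts the choice of $z_1$. \qed

\smallskip
The same proposition, or Lemma \ref{base}, gives (B) at all scales between $\ell$ and $L$. From now on Proposition \ref{pres} is available, and we use it and \eqref{4.4} without comment.

\section{Gaussian approximation}

From here to the end of Section 8 we write $D=D_\ell$ and $S=S_\ell$.

\begin{lemma}\label{indep}
Let $h$ be tame, $\sqrt L\le\la\le\ell$ and $t\le\la^2$. Take two disjoint intervals (``gaps'') of length $10W_\la$ in $[-\la^3,\la^3]$. The joint law of the part of $h_t$ between the gaps and the part beyond them is within $L^{-90}$ of the product of its marginals.
\end{lemma}

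\pf Run two independent copies from $h$. Let $g_s$ be the first copy between the middle halves of the gaps, the second copy beyond them, and the rounded linear interpolation on these middle halves. W.o.p.\ $g_s$ is a $(\la,30)$-flat height function for all $s\le t$. Let $|f|\le1$ be a cylinder function which does not depend on the gaps. The process $g_s$ has the right rates except near the middle halves. Transitions there change $P_{t-s}f$ by $O(L^{-100})$, by Lemma \ref{loc}. So $P_{t-s}f(g_s)$ is a martingale up to a total drift $O(L^{-95})$. \qed

\smallskip
Let $\mathcal Z$ solve $d\mathcal Z=\frac D2\Delta\mathcal Z\,dt+\sqrt S\,dB$ with $\mathcal Z_0=0$, where the $B(x)$ are independent Brownian motions.

\begin{prop}\label{gauss}
For tame $h$ and $T\le L^2$ there is a coupling such that
\[
\E\sup_{|x|\le L^{1+\theta}}|v_T(x)-G_{DT}v(x)-\mathcal Z_T(x)|\le L^{1/2-\theta}.
\]
\end{prop}

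\pf Let $r=L^{1-4\theta}$ and $\la=L^{0.99}$. Smooth both fields by $G_{Dr^2}$ and sample them on $r\Z$, at $d\le3L^{5\theta}$ points. By tameness and Gaussian estimates this changes them by at most $L^{1/2-2\theta+6b}$. By Kantorovich duality, it suffices to compare the two resulting vectors on test functions which are $1$-Lipschitz for the sup norm. We mollify the test function at scale $u=L^{1/2-2\theta}$. Its second partial derivatives are then $O(1/u)$, and its third derivatives along unit vectors of the sup norm are $O(d^2/u^2)$.

Divide $[0,T]$ into $n\le2L^{0.02}$ steps $[t_k,t_{k+1}]$ of length at most $\la^2$. Let $\xi_k$ be $v_{t_{k+1}}$ minus its conditional mean at time $t_k$. By $(\mathrm G_\la)$ and \eqref{3.2},
\[
G_{Dr^2}v_T=G_{D(T+r^2)}v+\sum_kY_k+O(n\la^{1/2-\alpha}L^{6b}),\qquad Y_k=G_{D(T+r^2-t_{k+1})}\xi_k .
\]
The smoothed $\mathcal Z_T$ is the analogous sum of independent Gaussian vectors. By $(\mathrm G_\la)$, the conditional covariances of $Y_k$ match the Gaussian ones up to $C\la^{1-\alpha/2}$, and both are $O(\la^2/r)$. Also $|Y_k|\le\la^{1/2}L^{6b}$ w.o.p. Lindeberg's replacement, one term at a time, therefore costs at most
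\[
Cn\frac{d^2\la^{1-\alpha/2}}u+Cn\frac{d^3\la^{5/2}L^{6b}}{u^2r}
\le C\sqrt L\,\big(L^{12\theta-0.029}+L^{23\theta-0.005+6b}\big).
\]
All the errors are $o(L^{1/2-\theta})$. \qed

\section{Loss of memory}

Below, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the usual norms for functions on $\Z$.

\begin{lemma}\label{lip}
If $h,h'$ are tame and agree outside $[-L^3,L^3]$, then
\[
\|\delta_hP_{2\ell^2}-\delta_{h'}P_{2\ell^2}\|\le\Ga\ell^{-3/2}\|h-h'\|_1 .
\]
\end{lemma}

\pf Using the path of flips from Lemma \ref{loc}, we may assume that $h,h'$ differ only at $0$. Take scales $\la_{i+1}=\la_i^{1+\gamma}$ with $\la_0\in[\ell^{\gamma/4},\ell^{\gamma/3}]$ and $\la_n=\ell$. Let $t_i=\la_1^2+\dots+\la_i^2$ and $\sigma_i=(\delta_h-\delta_{h'})P_{t_i}$.

For $i<n$, $(\mathrm R_{2\la_i})$ shows that the positive and negative parts of $\sigma_i$ have the same marginal outside $[-3W_{\la_i},3W_{\la_i}]$, up to $L^{-100}$. Apart from mass $O(L^{-100})$, they can thus be coupled on pairs of tame functions which agree outside this interval. By $(\mathrm C_{\la_{i+1}})$,
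\[
\|\sigma_{i+1}\|\le(\la_i/\la_{i+1})^{3/2-\gamma/4}\|\sigma_i\|+CL^{-100}.
\]
Iterating gives $\|\sigma_n\|\le\ell^{-3/2+\gamma}$. \qed

\smallskip
The next lemma drives two copies by the same Gaussian noise, while keeping them exactly equal outside a slowly growing interval. If $\iota=1$, a shift of the noise also cancels their initial difference.

\begin{lemma}\label{steer}
Let $\ell\Ga^{-200}\le\la\le\ell$, $T=n\la^2\le L^2$ and $\iota\in\{0,1\}$. Let $h,h'$ be tame, with $d=h'-h$ supported in $[-X,X]$, $X\le\ell\Ga^{100}$. Put
\[
\mathcal C^2=\frac\iota{T^2}\int_0^T\|G_{Dt}d\|_2^2\,dt .
\]
There is a coupling such that, except with probability $C\mathcal C+L^{-\theta/4}$, we have $h_T'(x)=h_T(x)$ for $|x|>X+15nW_\la$, and
\[
\|h'_T-h_T-(1-\iota)G_{DT}d\|_2^2\le L^{20b}\la\sqrt T .
\]
\end{lemma}

\pf We may assume $\mathcal C\le1$. Write $W=W_\la$ and $X_k=X+15kW$, and let the index $k$ stand for the time $k\la^2$. Suppose that $h_k,h_k'$ are tame and agree for $|x|>X_k$. Split $\Z$ into the inner region $|x|\le X_k+5W$, two adjacent gaps of length $10W$, and the outer region.

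Let $\mathcal Z_k$ be a fresh copy of $\mathcal Z_{\la^2}$. Sample the inner part of $h_{k+1}$ conditionally on $\mathcal Z_k$, using the coupling of Proposition \ref{gauss}. Sample the inner part of $h'_{k+1}$ in the same way from
\[
\mathcal Z_k'=\mathcal Z_k-u_k,\qquad u_k=\frac\iota n\,G_{D(k+1)\la^2}d .
\]
Independently sample one outer part, common to both. Finally fill in the gaps of each copy from its conditional law. By Lemmas \ref{loc} and \ref{indep}, up to errors $O(L^{-90})$ per step, each copy has the right law when its Gaussian input is centered.

The shifts $u_k$ are produced by the drift $-\iota G_{Dt}d/T$ in the equation for $\mathcal Z$. So their Cameron--Martin norms $c_k$ satisfy $\sum c_k^2\le C\mathcal C^2$. Hence the law of $(h'_k,\mathcal Z_k')_k$ is within $C\mathcal C$ of the unshifted law, and its density is bounded in $L^2$. In particular $h'_k$ stays tame w.o.p. It is enough to prove the bound for the shifted copy, since a maximal coupling then restores the correct marginal.

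The differences $d_k=h_k'-h_k$ satisfy, up to negligible tails,
\[
d_{k+1}=G_{D\la^2}d_k-u_k+e_k+\zeta_k .
\]
Here $e_k$ is the error of the Gaussian couplings on the inner region, and $\zeta_k$ is the restriction of $d_{k+1}$ to the gaps. The first two terms produce $(1-\iota)G_{DT}d$ at time $T$. Except with probability $C\mathcal C+CnL^{-\theta/2}$, all the $e_k$ are bounded by $L^{1/2-\theta/2}$. They then contribute at most $\Ga^{600}L^{1-\theta/2}\le\la$ to $\|d_n\|_2$.

W.o.p.\ $|\zeta_k|\le C\la^{1/2}L^{5b}$. Therefore
\[
\|G_{D(n-k-1)\la^2}\zeta_k\|_2^2\le s_k^2:=\frac{CL^{10b}W^2}{\sqrt{n-k}},\qquad\sum_{k<n}s_k^2\le L^{11b}\la\sqrt T .
\]
Without the shift, $\zeta_k$ would have conditional mean $O(L^{-80})$ by Lemma \ref{loc}, because $h_k=h_k'$ near the gaps. With the shift, the conditional mean of the $k$-th term has norm at most $Cc_ks_k$, up to the same error. By Cauchy--Schwarz these means sum to at most $C(\sum s_k^2)^{1/2}$.

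For the centered terms we use the inequality of \cite{P}: a Hilbert space martingale with increments bounded by $s_k$ exceeds $y$ in norm with probability at most $2\exp(-y^2/2\sum s_k^2)$. This completes the proof. \qed

\smallskip
In applications we adjust $\la$ by a bounded factor so that $n$ is an integer.

\begin{lemma}\label{heal}
If $h,h'$ are tame, agree for $|x|>\ell\Ga^{73}$, and $\|h-h'\|_2^2\le\ell^2\Ga^{-68}$, then $\|\delta_hP_{3\ell^2}-\delta_{h'}P_{3\ell^2}\|\le\Ga^{-10}$.
\end{lemma}

\pf Apply Lemma \ref{steer} with $\iota=1$, $\sqrt T=\ell\Ga^{-20}$ and $\la=\ell\Ga^{-113}$. Then $\mathcal C\le\Ga^{-14}$. The new difference vanishes for $|x|>\ell\Ga^{74}$ and has squared norm at most $\ell^2\Ga^{-132}$. Its $\|\cdot\|_1$ norm is thus at most $C\ell^{3/2}\Ga^{-29}$, and Lemma \ref{lip} concludes. \qed

\begin{prop}
$(\mathrm C_L)$ and $(\mathrm R_L)$ hold.
\end{prop}

\pf Put $\la=\ell\Ga^{-70}$. We always begin by running the two copies with the same clocks for time $L^{2/3}$. W.o.p.\ they become tame, and the disagreement spreads by at most $CL^{2/3}$.

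In the setting of $(\mathrm C_L)$ we then have $\|d\|_1\le\ell^{3/2}L^{6b}$. Apply Lemma \ref{steer} with $\iota=1$ and $T=L^2/2$. Here
\[
\mathcal C\le C\|d\|_1T^{-3/4}\le C\Ga^{-3/2}L^{6b}.
\]
The resulting pair satisfies the assumptions of Lemma \ref{heal}. Since $b\ll\gamma^2$, we obtain $(\mathrm C_L)$.

For $(\mathrm R_L)$, consider $(L,M)$-flat data which agree for $|x|>X$, where $X+Y\le W_L$. Let $\delta_\tau(Y,M)$ be the largest possible distance between their laws on $\{|x|>X+Y\}$ at a time $t\le\tau$, and write $\delta=\delta_{L^2}$. We prove below that, for each fixed $M$,
\begin{equation}\label{7.1}
\delta(L\log L,M)\le C\Ga^{-10},
\end{equation}
and that for some $M'=M'(M)$, up to a negligible term,
\begin{equation}\label{7.2}
\delta(2Y+L,M)\le C\frac{L^2}\tau\Big[\delta(Y,M')^2+\delta_\tau(L,M')\Big],\qquad1\le\tau\le L^2 .
\end{equation}
First take $\tau=\ell^2$, for which $\delta_\tau(L,M')\le2L^{-100}$ by Lemma \ref{loc}. Starting from \eqref{7.1}, a bounded number of iterations of \eqref{7.2} brings $\delta$ below $L^{-10}$. Then take $\tau=1$, for which $\delta_\tau$ is negligible. A bounded number of further iterations gives $\delta(CL\log L,100)\le L^{-1/\kappa}$. This implies $(\mathrm R_L)$.

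\smallskip
{\bf Proof of \eqref{7.1}}. Let $Y=L\log L$. For $t\le5\ell^2$, iterate Lemma \ref{loc}. Otherwise apply Lemma \ref{steer} with $\iota=0$ up to time $t-3\ell^2$, and call the resulting pair $g,g'$. Since $G_{DT}d$ is negligible for $|x|\ge X+Y/4$, the squares of $g'-g$ sum to at most $2L^{20b}\la L$ there. So there are points $x_\pm$ with $X+Y/4\le\pm x_\pm\le X+Y/2$ at which $|g'-g|\le n:=\lceil L^{10b}\sqrt\la\rceil$.

Let $g''$ be $\operatorname{median}(g-n,g',g+n)$ on $[x_-,x_+]$ and $g'$ elsewhere. It is a tame height function, and Lemma \ref{heal} applies to $g,g''$. By three applications of Lemma \ref{loc}, the laws started from $g''$ and $g'$ agree on $\{|x|>X+Y\}$ after time $3\ell^2$, up to $CL^{-100}$.

\smallskip
{\bf Proof of \eqref{7.2}}. Let $0\le f\le1$ depend only on $\{|x|>X+2Y+L\}$. On flat data, $P_sf$ is within $\delta(Y,M')$ of a function $f_s$ depending only on $\{|x|>X+Y+L\}$: take the infimum over flat data with the same outer part. Set $f_0=f$. For a partition $(t_i)$ of $[0,t]$ with mesh at most $\tau$,
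\[
P_tf-f_t=\sum_iP_{t-t_{i+1}}g_i,\qquad g_i=P_{t_{i+1}-t_i}f_{t_i}-f_{t_{i+1}} .
\]
On flat data $|g_i|\le2\delta(Y,M')$, up to a negligible term. Moreover $g_i$ is there within $\delta_\tau(L,M')$ of a function $\tilde g_i$ depending only on $\{|x|>X+Y\}$, which by truncation obeys the same bound everywhere. For our two initial data, the values of $f_t$ coincide, and the values of $P_{t-t_{i+1}}\tilde g_i$ differ by at most $C\delta(Y,M')^2$. Proposition \ref{pres}(a) has been used twice, and this determines $M'$. \qed

\section{Renormalization of the coefficients}

In this section the reflection symmetry rules out a drift. Write $W=W_\ell$, and call $f$ \emph{odd} if $f(\check\eta)=-f(\eta)$. For tame $h$ and $\ell^2\le t\le2L^2$ we have, near the origin,
\begin{equation}\label{8.1}
|\nabla^iG_{Dt}v|\le CL^{5b}\,t^{1/4-i/2},\qquad1\le i\le4 .
\end{equation}

\begin{lemma}\label{resp}
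Fix $M$, and let $|f|\le1$ depend on $\eta(x)$, $-25W<x\le25W$. There are numbers $|f_0|\le1$ and $|f_1|\le CW^{3/2}$ such that, for $M$-tame $h$ and $3\ell^2\le t\le L^2$, with $\delta=W/\sqrt t$,
\[
|P_tf(h)-f_0|\le L^{7b}\delta^{1/2}.
\]
If $f$ is odd, then
\[
|P_tf(h)-f_1\,\Delta G_{Dt}v(0)|\le L^{14b}\delta^2 .
\]
\end{lemma}

\pf We may assume that $\delta$ is smaller than a fixed constant, since otherwise \eqref{8.1} suffices. Let $g=P_{2\ell^2}f$. Join two tame data by flips, after matching their heights at $0$. Use Lemma \ref{lip} for flips in $[-30W,30W]$ and Lemma \ref{loc} for the others. This gives
\[
|g(h)-g(h')|\le\Ga^2\ell^{-1/2}\osc_{[-30W,30W]}(h-h')+L^{-50}.
\]
By inf-convolution and truncation, $g$ is within $L^{-50}$, on tame data, of a function $\tilde g$ of the real vector $(v(x)-v(x-1))_{-30W<x\le30W}$, with $|\tilde g|\le1$ and the same Lipschitz constant. If $f$ is odd, we antisymmetrize $\tilde g$ under $x\mapsto1-x$.

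Let $s=t-2\ell^2$. By Proposition \ref{gauss}, $P_tf(h)$ is within $C\Ga^3L^{-\theta}\le\delta^2$ of the Gaussian integral
\[
\mathcal E(\mathbf m,\mathbf C)=\int\tilde g\;d\mathcal N(\mathbf m,\mathbf C),\qquad\mathbf m=\nabla G_{Ds}v,\quad\mathbf C=\frac SD(\mathrm{Id}-G_{2Ds}),
\]
with $\mathbf m$ and $\mathbf C$ restricted to the window. The matrix $\mathbf C$ is within $C\delta$ of $\mathbf C_\infty=(S/D)\mathrm{Id}$ in Hilbert--Schmidt norm. Differentiate the Gaussian density and use $|\tilde g|\le1$. The first two derivatives of $\mathcal E$, for the Euclidean and Hilbert--Schmidt norms, are then bounded independently of the dimension.

By \eqref{8.1} we can write $\mathbf m=\mathbf m_0+k\mathbf x+\mathbf m_2$. Here $\mathbf m_0$ is constant, $\mathbf x(x)=x-\frac12$ and $k=\Delta G_{Ds}v(0)$. The three terms have norms at most $CL^{5b}$ times $\delta^{1/2}$, $\delta^{3/2}$ and $\delta^{5/2}$ respectively. The first claim follows with $f_0=\mathcal E(0,\mathbf C_\infty)$.

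If $f$ is odd, then $\mathcal E(\mathbf m_0,\mathbf C)=0$, because this Gaussian law is invariant under $x\mapsto1-x$. Let $f_1$ be the derivative of $\mathcal E$ at $(0,\mathbf C_\infty)$ in the direction $\mathbf x$. Expanding around $\mathbf m_0$ gives $\mathcal E(\mathbf m,\mathbf C)=kf_1+O(L^{10b}\delta^2)$. By \eqref{8.1} we may replace $s$ by $t$ in $k$. \qed

\begin{prop}
$(\mathrm G_L)$ holds for suitable $D_L,S_L$.
\end{prop}

\pf During the first $L^{2/3}$ units of time the heights move by $O(L^{1/6+b})$, which is far below the allowed errors. So we may start from a tame $h$, provided that we obtain errors $o(L^{1/2-\alpha})$ and $o(L^{1-\alpha/2})$. Likewise a last incomplete step of length less than $\ell^2$ is covered by $(\mathrm G_\ell)$. Let then $t=n\ell^2\le L^2$, write $G=G_{D\ell^2}$, and let the index $k$ stand for the time $k\ell^2$.

The function $e(h)=\E_hv_{\ell^2}(0)-Gv(0)$ depends only on $\eta$, and it is odd by \eqref{2.1}. With $e_k(x)=e(\tau_xh_k)$ and martingale differences $\xi_k$,
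\begin{equation}\label{8.2}
v_n=G^nv+\sum_{k<n}G^{n-1-k}(e_k+\xi_k).
\end{equation}
By $(\mathrm G_\ell)$ and Lemma \ref{loc}, on tame data $e=\ell^{1/2-\alpha}f+O(L^{-80})$, with $f$ odd and as in Lemma \ref{resp}. Hence, for $k\ge3$,
\[
\E e_k=\ell^{1/2-\alpha}\big[f_1\Delta G^kv+O(L^{15b}/k)\big].
\]
Summing, we obtain
\[
\E v_n=G^nv+n\ell^{1/2-\alpha}f_1\Delta G^{n-1}v+O(\ell^{1/2-\alpha}L^{16b}).
\]
Set $D_L=D+2\ell^{-3/2-\alpha}f_1$, so that $|D_L-D|\le C\ell^{-\alpha}\log^3\ell$. By \eqref{8.1} and Taylor's formula, the first two terms equal $G_{D_Lt}v$ up to the same error. This error is $o(L^{1/2-\alpha})$, since $b\ll\gamma$.

We turn to the covariance. The terms $e_k$ in \eqref{8.2} add up to $O(\Ga^2\ell^{1/2-\alpha})$, so they contribute $o(L^{1-\alpha/2})$. The conditional covariance of $\xi_k(x)$ and $\xi_k(x+z)$ is
\[
S\int_0^{\ell^2}G_{2Ds}(0,z)\,ds+r_z(\tau_xh_k).
\]
On tame data $|r_z|\le\ell^{1-\alpha/2}$ by $(\mathrm G_\ell)$, and $r_z=O(L^{-80})$ for $|z|>20W$ by Lemma \ref{indep}. The first term produces exactly $S\int_0^tG_{2Ds}(0,y)\,ds$.

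In the second term we replace $G^{n-1-k}(y,x+z)$ by $G^{n-1-k}(y,x)$. By the gradient bound on the heat kernel, the total cost is $\ell^{1-\alpha/2}\log^CL$; the last step is bounded directly. What remains involves only $\bar r=\sum_{|z|\le20W}r_z$. By Lemmas \ref{loc} and \ref{resp}, for $k\ge3$,
\[
\E\,\bar r(\tau_xh_k)=\ell^2S'+O(\ell^{2-\alpha/2}L^{8b}k^{-1/4}),
\]
with a constant $|S'|\le C\ell^{-\alpha/2}\log^2\ell$. Since $G^{2(n-1-k)}(0,y)\le C/(\ell\sqrt{n-k})$ for $k<n-1$, the errors sum to at most
\[
C\ell^{1-\alpha/2}L^{8b}n^{1/4}\le C\ell^{1-\alpha/2}L^{8b}\Ga^{1/2}=o(L^{1-\alpha/2}).
\]
The constant term is a Riemann sum for $S'\int_0^tG_{2Ds}(0,y)\,ds$, with error $O(\ell|S'|)$. Set $S_L=S+S'$. Replacing $D$ by $D_L$ in the covariance costs $O(L|D_L-D|)$. \qed

\smallskip
This closes the induction and proves Theorem \ref{ind}.

\section{Proof of Theorems \ref{T1} and \ref{T2}}

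By \eqref{3.2}, $D_\ell$ converges uniformly on $[\frac a2,1-\frac a2]$ to a function $D$, with $|D-1|\le C\ell_0^{-\alpha}$. If $|\rho-\rho'|\le\la^{-4}$, the datum used for \eqref{3.2} is flat for both slopes. Hence $|D(\rho)-D(\rho')|\le C\la^{-\alpha}$, and $D$ is continuous. The proof of Lemma \ref{good}(ii) now gives the sharper conclusion
\begin{equation}\label{9.1}
\vf_t(z)\le\tfrac12D(\vf_x(z))\,\vf_{xx}(z)+o(\vk).
\end{equation}

We next construct $\mu_\rho$. Let $|f|\le1$ depend on $\eta$ in $[-\sqrt L,\sqrt L]$. By Proposition \ref{pres} and Lemma \ref{resp}, $P_tf(h)$ is within $L^{-\gamma/4}$ of a constant $f^{(L)}$, for all $(L,100)$-flat $h$ and $t\in[L^2/2,L^2]$. For $L^{1/3}\le\la\le L^{2/3}$, the function $h_{L^2-\la^2}$ is $\la$-flat w.o.p. So $|f^{(L)}-f^{(\la)}|\le3\la^{-\gamma/4}$ whenever both are defined. These constants therefore converge and define a probability measure $\mu_\rho$. For the same $f,h,t$,
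\begin{equation}\label{9.2}
|P_tf(h)-\mu_\rho(f)|\le CL^{-\gamma/4}.
\end{equation}
Applying \eqref{9.2} to $[\rho x]$ and its translates shows that $\mu_\rho$ is invariant, translation invariant and continuous in $\rho$.

Take for $f$ the indicator of $\la$-flatness, with $\la=L^{1/8}$. We see that $h$ is $\la$-flat with $\mu_\rho$-probability tending to one, so the density is $\rho$. For local $f,g$ and $\la=|x|^{1/3}$, the function $P_{\la^2}(f\cdot g\circ\tau_x)$ factorizes up to $o(1)$. By invariance and \eqref{9.2}, $\mu_\rho$ is mixing.

The following lemma turns macroscopic information into flatness.

\begin{lemma}\label{le}
Let $\rho\in[a,1-a]$. Consider local processes in $Q_L(x,t)$, $L\to\infty$, such that $L^{-1}\osc_{Q_L(x,t)}v\to0$ in probability. Let $\la=L^{1/30}$. With probability tending to one, $h_{t-\la^2}$ is $\la$-flat at $x$ for a slope $\rho+o(1)$. Consequently the law of $\tau_x\eta_t$ converges to $\mu_\rho$.
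\end{lemma}

\pf We work on the event of Lemma \ref{good}. We claim that there are $\vartheta,\delta_0>0$ such that, for large $L$, $\sqrt L\le r\le L$, $r^{-1/5}\le\delta\le\delta_0$ and $\sigma\in[\frac{3a}4,1-\frac{3a}4]$,
\[
\osc_{Q_r}(h-\sigma x)\le\delta r\quad\Longrightarrow\quad\osc_{Q_{\vartheta r}}(h-\sigma'x)\le\vartheta^{3/2}\delta r
\]
for some $\sigma'$ with $|\sigma'-\sigma|\le C\delta$.

If not, take a sequence of counterexamples with $\delta\to0$, $L\to\infty$ and $\sigma$ convergent. Rescale $h-\sigma x$, minus a constant, to the unit cylinder, and divide by $\delta r$. By Lemma \ref{hol}(a), a subsequence converges uniformly on $Q_{1/2}$. Apply \eqref{9.1} and its mirror image with $\vk=\delta/r$, for which $R=o(r)$. They show that the limit is a viscosity solution, hence a smooth solution, of $u_t=\frac12D(\sigma)u_{xx}$. On $Q_\vartheta$ it is within $C\vartheta^2$ of an affine function of $x$. This is a contradiction when $\vartheta$ is small.

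Iterate the claim from $r=L$ until $\delta<r^{-1/5}$. This happens at some $r\ge cL^{5/7}$, and the slope changes by $o(1)$ in total. Lemma \ref{hol}(b) then gives the modulus $C(r^{-0.1}s^{0.9}+s^{1/2+5\kappa}+L^{3b})$ in $Q_{r/2}$. This is less than $\om_\la(s)$ for $s\le2\la^4$. The last assertion follows from \eqref{9.2}, the continuity of $\mu_\rho$ and the finite speed of propagation. \qed

\smallskip
\noindent{\bf Proof of Theorem \ref{T1}}. Suppose that $h_0(x)/x\to\rho$ as $|x|\to\infty$. For each $\delta>0$ and large $L$ we have $|v_0(x)|\le\delta\sqrt{L^2+x^2}$. The barrier of Proposition \ref{pres}, with $r=L$ and $H=\delta L$, gives $\osc_{Q_L(0,L^2)}v\le C\delta L$ w.o.p. Lemma \ref{le} now gives convergence to $\mu_\rho$. Uniqueness follows from the ergodic theorem. \qed

\smallskip
\noindent{\bf Proof of Theorem \ref{T2}}. Let $\Phi'=D$, so that \eqref{2.3} reads $\partial_t\rho=\frac12\partial_r^2\Phi(\rho)$. Its weak solution is unique by the usual $H^{-1}$ estimate. Let $u$ be the corresponding height profile: $u_r=\rho$ and $u_t=\frac12\partial_r\Phi(\rho)$.

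Approximate $\rho_0$ in $L^1$ by a smooth profile with the same mass and values in $[a,1-a]$. Then approximate $D$ uniformly by smooth functions $D^n$. Let $u^n$ be the smooth solution of $u_t=\frac12D^n(u_r)u_{rr}$ with this datum. By the maximum principle, applied to $u^n_r$ and $u^n_t$, we have $u^n_r\in[a,1-a]$, and $u^n_{rr}$ is bounded uniformly in $n$. So for each $\delta>0$ and large $n$, the functions $u^n\pm\delta(1+t)$ are strict super- and subsolutions for $D$.

Lift the heights to $\Z$, and correct the slope of these barriers by $o(1)$ to match the number of particles. Lemma \ref{comp} applies on the ring with $r=H=L=N$ and no lateral boundary. By compactness and uniqueness, $u^n$ approaches $u$ uniformly as the approximations are removed. Hence $N^{-1}h_{N^2t}([Nr])\to u(r,t)$ in probability, uniformly on compact sets. This is the hydrodynamic limit.

For $t>0$, $\rho$ is continuous by the De Giorgi--Nash theorem. The weak form of $u_t=\frac12\partial_r\Phi(\rho)$ then shows that $u(r',t')-\rho(r,t)r'$ has oscillation $o(s)$ on $Q_s(r,t)$. So Lemma \ref{le} applies with $L=s_NN$ and $s_N\to0$ slowly. \qed

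\section{The stationary profile: proof of Theorem \ref{T3}}

Let $g_+(\rho)=j(1-\rho^K)$ and $g_-(\rho)=j(1-(1-\rho)^K)$. Extend $D$ continuously by constants to $[0,1]$. Then \eqref{2.4} means that $\Phi(\rho^*)$ is linear with slope $J$, that $\rho^*(-1)=1-\rho^*(1)$, and that $y=\rho^*(1)$ solves
\[
\Phi(y)-\Phi(1-y)=2g_+(y).
\]
The left side increases and the right side decreases, so there is exactly one solution. As $\eps\to0$ it tends to the solution for $D\equiv1$, which lies in $(\frac12,1)$. We can therefore choose $a$ so that $\rho^*$ takes values in $[2a,1-2a]$.

Heights are now defined for $-N-1\le x\le N$. A birth at $y$ raises $h(x)$ by one for $x\ge y$, and a death at $y$ raises it for $x<y$. So the reservoirs change heights only in the two layers, and $h(N)$ counts the births.

\begin{prop}\label{bar}
Let $\psi\in C^{2,1}([-1,1]\times[0,T])$ satisfy $\psi_r\in[a,1-a]$ and
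\begin{equation}\label{10.1}
2\psi_t>D(\psi_r)\psi_{rr}\ \text{ on }[-1,1],\qquad2\psi_t>g_\pm(\psi_r)\ \text{ at }r=\pm1 .
\end{equation}
If $h_0(x)\le N\psi(x/N,0)$, then $h_t(x)\le N\psi(x/N,t/N^2)+o(N)$ for all $x$ and $t\le TN^2$, with probability tending to one uniformly in $h_0$. The same holds with all inequalities reversed.
\end{prop}

\pf Take $L=N$. Lemma \ref{comp}, and hence \eqref{9.1}, remain valid for cylinders of radius at most $\sqrt N$ which meet a layer but stay farther than $R_0$ from the endpoints. Indeed, w.o.p.\ the reservoir clocks ring at most $\log^2N$ times during such a cylinder, and each ring changes the heights by at most one. It suffices to start a new round after each ring.

Fix $\delta>0$ and let
\[
\vf=N\psi(x/N,t/N^2)+\delta N+(N-x)^{3/5}+(N+1+x)^{3/5}.
\]
Suppose that $h$ first reaches $\vf$ at $(x,t_*)$. For small $\delta'>0$ we have $t_*\ge\delta'N^2$ w.o.p. To see this, control $h$ within $\delta N/10$ of the endpoints by its Lipschitz property and the number of rings. In the remaining interval apply Lemma \ref{comp}, with a smooth approximation of $N\psi(\cdot/N,0)+\delta N/2+Ct/N$ as barrier.

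Let $s$ be the distance from $x$ to the nearest endpoint. If $s\ge N^b$, take $\vk=\max(1/N,s^{-7/5})$. Then $R=o(s)$ and $\vf_t-\frac12D(\vf_x)\vf_{xx}\ge c\vk$, which contradicts \eqref{9.1}.

Let then $s<N^b$, say at the right endpoint. We have $h_{t_*}(N)\ge\vf(N,t_*)-2N^b$. During $[t_*-N^{5/4},t_*]$, both $h(N)$ and $\vf(N,\cdot)$ change by $O(N^{1/4})$. Also $h\le\vf+1$ at the inner edge of $I_+$. So throughout this interval the density in $I_+$ is at least $\psi_r-o(1)$, where $\psi$ is evaluated at $(1,t_*/N^2)$.

Births therefore have intensity at most $(g_+(\psi_r)+o(1))/(2N)$. By a martingale estimate, uniform over such time intervals, their number is at most $\frac12(g_+(\psi_r)+o(1))N^{1/4}$. Meanwhile $\vf(N,\cdot)$ grows by $(\psi_t+o(1))N^{1/4}$. By \eqref{10.1}, $h(N)>\vf$ at time $t_*-N^{5/4}$, a contradiction.

The left endpoint and the lower bound are treated in the same way, using that $g_+$ decreases and $g_-$ increases. \qed

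\smallskip
We now construct barriers near $u^*(r)=\int_{-1}^r\rho^*$. Use the coordinate $y=\int_{-1}^rdr'/D(\rho^*(r'))\in[0,Y]$. For a $C^2$ function $\chi(y,t)$ and small $\sigma>0$, let
\[
\psi(r,t)=\frac{Jt}2+\sigma\chi(0,t)+\int_{-1}^r\Phi^{-1}\big(\Phi(\rho^*)+\sigma\chi_y\big)\,dr'=u^*+\frac{Jt}2+\sigma\chi+o(\sigma).
\]
Then $D(\psi_r)\psi_{rr}=J+\sigma\chi_{yy}/D(\rho^*)$ and $2\psi_t=J+2\sigma\chi_t+o(\sigma)$. Let $c_\pm=|g_\pm'|/D>0$, evaluated at $\rho^*(\pm1)$. Condition \eqref{10.1} holds for small $\sigma$ provided that
\begin{equation}\label{10.2}
2\chi_t>\frac{\chi_{yy}}{D(\rho^*)},\qquad2\chi_t>-c_+\chi_y\ \text{ at }Y,\qquad2\chi_t>c_-\chi_y\ \text{ at }0 .
\end{equation}
Let $U_t(x)=N^{-1}h_{N^2t}(x)-u^*(x/N)-Jt/2$. The choices $\chi=\pm(1+t)$ show that, on bounded time intervals and up to $o(1)$ in probability,
\begin{equation}\label{10.3}
\min U_0\le U_t\le\max U_0 .
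\end{equation}

Suppose that $\osc U_0\ge c_0>0$, and normalize $\max U_0=0$. By the Lipschitz property, $U_0\le-c_0/2$ on an interval $[y_0-s_0,y_0+s_0]\subset[0,Y]$. Here $s_0$ depends only on $c_0$, and $y_0$ can be taken from a finite set. Put
\[
\Theta=e^{-Mt}\,p_+^3,\qquad p=(s_0+\vartheta t)^2-(y-y_0)^2,\qquad0\le t\le T:=Y/\vartheta .
\]
For small $\vartheta$ and then large $M$, the function $-\Theta$ satisfies \eqref{10.2} with weak inequalities. At the endpoints this follows from $|y-y_0|\ge s_0$. In the interior it amounts to
\[
-Mp^2+6\vartheta(s_0+\vartheta t)p\le\frac{24(y-y_0)^2-6p}{2D(\rho^*)}\qquad\text{where }p>0,
\]
which holds for large $M$ because $p+(y-y_0)^2\ge s_0^2$.

Since $\Theta(\cdot,T)>0$ on $[0,Y]$, we can choose $\delta>0$ such that $\chi=\delta(1+t)-\Theta$ is negative at time $T$. This $\chi$ satisfies \eqref{10.2}, and for small $\sigma$ the barrier lies above the initial datum. Proposition \ref{bar} and \eqref{10.3} give $\osc U_T\le\osc U_0-c_1$ with probability tending to one, where $c_1>0$ does not depend on $N$ or on the datum.

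Now $\osc U_t$ is a bounded function of $\eta_{N^2t}$, so its mean under $\nu_N$ is constant in time. Together with \eqref{10.3}, this forces $\nu_N(\osc U_0\ge c_0)\to0$ for every $c_0$. The empirical density thus converges to $\rho^*$.

By \eqref{10.3} again, in the stationary process $U_t(x)$ is constant in $x$ and $t\le1$, up to $o(1)$ in probability. The number of births up to time $N^2$, divided by $N$, therefore tends to $J/2$. It is uniformly integrable, and this gives the mean current.

Finally, Lemma \ref{le} applies around each point $[Nr_i]$, with slope $\rho^*(r_i)$ and $L=s_NN$, where $s_N\to0$ slowly. During the last $\la^2$ units of time the evolutions near different points are conditionally independent, up to a negligible error. The product formula follows from \eqref{9.2}. \qed

\end{document}
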